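# The Bateman–Diamond conjecture and optimal remainders in Beurling's prime number theorem

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A Beurling system is a sequence of real "primes" $1<p_1\le p_2\le\dots\to\infty$, together with the "integers" they generate, counted with multiplicity. Let $N,\pi,\psi$ be the usual counting functions. Suppose that, for some $a,c>0$,
$$N(x)=ax+O\big(x\exp(-c\log^\beta x)\big).\tag{N}$$
Malliavin's problem asks for the supremum $\alpha^*(\beta)$ of the $\alpha$ for which (N) implies $\psi(x)=x+O(x\exp(-c'\log^\alpha x))$ with some $c'>0$.

**Previous results.** Landau's prime number theorem and the example of Diamond, Montgomery and Vorhauer [DMV] give $\alpha^*(1)=1/2$. For $0<\beta<1$, the zeta function need not continue beyond $\Re s=1$. Malliavin [Ma] proved $\alpha^*\ge\beta/10$, and Hall [Ha] proved $\alpha^*\ge\beta/7.91$. The best lower bound I know is $\beta/(\beta+6.91)$ [DZ, Theorem 16.8].

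In 1969 Bateman and Diamond [BD] conjectured the value $\beta/(\beta+1)$. Broucke [Br] proved $\alpha^*\le\beta/(\beta+1)$. Broucke, Debruyne and Vindas [BDV] solved the converse problem, from primes to integers, and described this one as wide open.

For the weaker hypothesis
$$N(x)=ax+O(x/\log^\gamma x),\tag{N$'$}$$
Beurling [Be] proved $\psi(x)\sim x$ when $\gamma>3/2$. If (N′) holds for every $\gamma$, the remainder saves every power of $\log x$ (Nyman; see [DV]). For fixed large $\gamma$, the best exponent I know is Wegmann's [We], which is about $\gamma/3$.

**New results.** We prove the conjecture. We also determine the optimal $c'$ in terms of a single absolute constant, defined by a power sum problem.

An *$n$-array* is a family of complex numbers $\alpha_{kj}$ ($1\le k\le n^2$, $1\le j\le n$) whose power sums $s_k(m)=\sum_j\alpha_{kj}^m$ satisfy
$$2\Re\sum_{k}s_k(m)e^{ik\theta}\le1\qquad(m=1,2,\dots;\ \theta\in\mathbb R).\tag{1}$$
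Let $r_n$ be the supremum of the moduli of all entries of $n$-arrays, and put
$$\Lambda=\liminf_{n\to\infty}n(1-r_n).$$
Section 2 shows that $1/35\le\Lambda\le4/3$.

**Theorem 1.** Let $0<\beta<1$, $c>0$, and
$$C=\min_{L>0}\Big(cL^\beta+\frac{\Lambda}{L}\Big)=(1+\beta)\,c^{1/(1+\beta)}(\Lambda/\beta)^{\beta/(1+\beta)}.$$
Consider the estimate
$$\psi(x)=x+O\big(x\exp(-C'(\log x)^{\beta/(1+\beta)})\big).$$

(a) If $C'<C$, it holds for every system satisfying (N).

(b) If $C'>C$, it fails for some system satisfying (N).

In particular, $\alpha^*(\beta)=\beta/(\beta+1)$.

By partial summation, the same is true for $\pi(x)-\operatorname{Li}(x)$.

**Theorem 2.** (a) If (N′) holds with $\gamma>2$, then
$$\psi(x)=x+O\Big(\frac{x(\log\log x)^{2\gamma}}{(\log x)^{\gamma-2}}\Big).$$

(b) If $\gamma>3/2$ and $\delta>\gamma-2+\frac{2}{2\gamma+1}$, some system satisfies (N′) but not $\psi(x)=x+O(x/\log^\delta x)$.

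Thus the loss of two logarithms in (a) cannot be replaced by a smaller loss valid for all $\gamma$. I do not determine the numerical value of $\Lambda$, or the exact exponent in Theorem 2 for a fixed $\gamma$.

**Method.** The guiding idea is due to Pintz [Pi] and, for Beurling systems, to Révész [Re]: the remainder has the size of the largest term of the explicit formula. A density theorem gives the upper bound. Turán's power sum theorem and a local count of zeros give the lower bound.

Révész needs a power saving in $N(x)$, so that there are zeros to work with. We use instead the zeros of a truncated zeta function that depends on $x$. It has no Euler product, but it is close enough to $\zeta$ in $\Re s>1$ to inherit the necessary positivity.

We also use Landau's local method and the Halász–Montgomery argument. (Landau's method is the subject of the recent preprint [BR], which I have not been able to consult.) The examples follow the general plan of [DMV, Br].

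Three results are quoted.

**(L)** [MV, Lemmas 6.1, 6.3] Suppose $W$ is analytic and $|W|\le e^M|W(z_0)|$ on $|z-z_0|\le4$, with $M\ge1$ and $W(z_0)\ne0$. Then $W$ has $O(M)$ zeros $\rho$ in $|z-z_0|\le3$, and $W'/W=\sum_\rho(z-\rho)^{-1}+O(M)$ on $|z-z_0|\le2$.

**(T)** (Turán's second main theorem [Tu].) If $\max_{j\le R}|z_j|=1$ and $m\ge0$ is an integer, then some integer $y\in(m,m+R]$ satisfies $|\sum_j z_j^y|\ge(R/(A_0(m+R)))^R$. Here $A_0$ is absolute.

**(D)** [BV] Let $F$ be continuous, nondecreasing and unbounded, with $F(1)=0$ and $F(x)\ll x/\log x$. Then there is a Beurling system such that, for $x\ge1$ and real $t$,
$$\sum_{p\le x}p^{-it}-\int_1^xy^{-it}\,dF(y)\ll\sqrt{x\log(2+|t|)}.$$

## 2. Arrays

By (1), the $-s_k(m)$ are Fourier coefficients of a nonnegative function of mean 1. So $|s_k(m)|\le1$, and
$$\sum_{m\ge1}s_k(m)w^m=\sum_j\frac{\alpha_{kj}w}{1-\alpha_{kj}w}\tag{2}$$
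is analytic for $|w|<1$. Hence $|\alpha_{kj}|\le1$. The substitution $\alpha_{kj}\mapsto e^{ik\phi}\alpha_{kj}$ preserves (1), so any one nonzero entry can be made positive.

**Lower bound for $\Lambda$.** Let $r>0$ be an entry of row $k$. Integration against $3+4\cos k\theta+\cos2k\theta\ge0$ gives $4\Re s_k(m)+\Re s_{2k}(m)\le3$, with absent rows read as zero. Each term on the right of (2) has real part at least $-1/2$. Therefore
$$\frac{4rw}{1-rw}\le\frac{3w}{1-w}+\frac{5n}2\qquad(0<w<1).$$
Taking $w=1-1/(5n)$ gives $\Lambda\ge8/35-1/5=1/35$.

**Upper bound for $\Lambda$.** Write $1-(w+\dots+w^n)/n=\prod_j(1-a_jw)$. One $a_j$ equals 1. By Newton's identities, $\sum_j a_j^m=(1+1/n)^m-1$ for $m\le n$, and each later power sum is the average of the preceding $n$. So $0\le\sum_j a_j^m\le e^{m/n}-1$ for all $m$.

Put $\alpha_{1j}=e^{-4/(3n)}a_j$, and let the other rows vanish. With $y=e^{-m/(3n)}$ we have $0\le s_1(m)\le y-y^4<1/2$. This is an array, so $\Lambda\le4/3$.

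**Lemma 1.** For fixed $A$, each row of an $n$-array has $O(\sqrt n)$ entries with $\Re\alpha\ge1-A/n$.

*Proof.* For $w=1-n^{-1/2}$, (2) gives
$$\sum_j\frac{1-|\alpha_{kj}|^2w^2}{|1-\alpha_{kj}w|^2}\le n+2\sqrt n.$$
All terms are positive. The entries in question satisfy $|1-\alpha|^2\le2A/n$, so each contributes $\gg\sqrt n$. ∎

## 3. The truncated zeta function

Throughout, $u=\log x$ is large and a hat denotes the Laplace transform. Implied constants may depend on the system and on fixed parameters. Define measures on $[0,\infty)$ by
$$\mu=\sum_n\frac{\delta_{\log n}}n,\qquad\mathfrak p=\sum_p\sum_{k\ge1}\frac{\delta_{k\log p}}{kp^k},$$
summing over the generalized integers and primes. Let $\mathfrak m$ be $\mu$ weighted by the Möbius function, so that $|\mathfrak m|\le\mu$ and $\mu*\mathfrak m=\delta_0$. Put
$$Z(z)=\zeta(1+z)=\hat\mu(z)=\exp\hat{\mathfrak p}(z),\qquad H=-Z'/Z.$$

### Smoothing

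Given $T\ge3$, put $\ell=\lceil20\log(uT)\rceil$ and $h=9/T$. We will always have $\ell h\le1$. Define
$$\Phi(z)=\Big(\frac{e^{h(1+z)}-1}{h(1+z)}\Big)^\ell=\int e^{(1+z)w}\varphi(w)\,dw,$$
where $\varphi$ is a probability density on $[0,\ell h]$. Then $\Phi(0)=1+O(\ell/T)$. For $|\Re z|\le1$ we have $|\Phi(z)|\le e^2$, and
$$|\Phi(z)|\le\Big(\frac T{3|\Im z|}\Big)^\ell\le(uT)^{-20}\qquad\text{if }|\Im z|\ge T.\tag{3}$$
For $y\in[u-1,u]$ and a height $T'\ge T$ (equal to $T$ unless stated otherwise), put
$$I(D)=\frac1{2\pi i}\int_{1/u-iT'}^{1/u+iT'}D(z)\Phi(z)e^{zy}\frac{dz}{1+z}.$$

**Lemma 2.** Let $(S,D)$ be $(N,Z)$ or $(\psi,H)$, and suppose $D(1/u)\ll u$. If $I(D)=A+O(\eta)$ uniformly in $y$, with $A$ constant, then $S(x)/x=A+O(\eta+\ell/T)$.

*Proof.* By (3), extending the integral to the whole line costs $O(1/T)$. The full integral is $J(y)=e^{-y}\int S(e^{y+w})\varphi(w)\,dw$. Since $S$ is nondecreasing, $e^{-\ell h}J(u-\ell h)\le S(x)/x\le J(u)$. ∎

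### Truncation

Until the end of Section 5, assume (N′) for some $\gamma>2$. This is implied by (N). Put $E(v)=e^{-v}N(e^v)-a$. For $\Re z>0$,
$$Z(z)=(1+z)\Big(\frac az+\int_0^\infty E(v)e^{-zv}dv\Big).$$
Since $(1+v)E(v)$ is integrable,
$$H(z)=1/z+O(1)\qquad(\Re z>0,\ |z|\text{ small}).\tag{4}$$
We also have $\mu([0,Y])\ll Y$ for $Y\ge1$. Positivity of $\mathfrak p$ gives
$$|Z(z)|,\ |1/Z(z)|,\ |H(z)|\ll1/\sigma\qquad(\Re z\ge\sigma,\ 0<\sigma\le1).\tag{5}$$

Define
$$Z_Y(z)=(1+z)\Big(\frac az+\int_0^YE(v)e^{-zv}dv\Big),\qquad H_Y=-Z_Y'/Z_Y.$$
The function $zZ_Y(z)$ is entire. Partial integration gives
$$\int_{[0,Y]}e^{-zv}d\mu(v)=Z_Y(z)+e^{-zY}\big(E(Y)-a/z\big).\tag{6}$$
If $|\Re z|\le A/Y$, the integral in $Z_Y$ is at most $e^A\|E\|_1$ in modulus. So for fixed $A$ there is $t_0>0$ such that, for large $Y$,
$$Z_Y(z)\ne0\qquad(|\Re z|\le A/Y,\ |\Im z|\le t_0).\tag{7}$$

**Lemma 3.** Suppose that $Y\to\infty$, $Y=o(u)$ and $3\le T\le e^Y$. Suppose also that $Z_Y=(1+o(1))Z$ uniformly for $1/u\le\Re z\le4$, $|\Im z|\le6T$.

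(a) For $|t|\le5T$, the function $Z_Y$ has $O(Y)$ zeros $\rho$ with $|\rho-1-it|\le3$. They satisfy $\Re\rho<1/u$, and
$$H_Y(z)=\frac1z-\sum_\rho\frac1{z-\rho}+O(Y)\qquad(z=\sigma+it,\ |\sigma|\le1).$$

(b) For some constant $c_1>0$, the function $Z_Y$ has no zeros with $-c_1/Y\le\Re z\le4$, $|\Im z|\le2T$.

*Proof.* Apply (L) to $W=zZ_Y$ with $z_0=1+it$. We have $|W(z_0)|\gg1$, and $|W|\ll T^2e^{3Y}$ on the disc. This proves (a).

Let $-b+it$ be a zero with $-1/u<b\le1/Y$ and $|t|\le2T$. By (7), $|t|\ge t_0$. Put $\sigma=\delta/Y$ with $\delta>0$ fixed. Cauchy's estimate for $\log(Z_Y/Z)$ gives $H-H_Y=o(Y)$ at $\sigma+it$ and $\sigma+2it$. By (a) and (4),
$$0\le3H(\sigma)+4\Re H(\sigma+it)+\Re H(\sigma+2it)\le\frac3\sigma-\frac4{\sigma+b}+A_1Y,$$
with $A_1$ independent of $\delta$. Taking $\delta=1/(2A_1)$ gives $b\ge\sigma/7$. ∎

## 4. Proof of Theorem 1(a)

Assume (N), and write $f(v)=cv^\beta$ and $\omega=u^{\beta/(1+\beta)}$. Define $T$ and $Y$ by
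$$T=e^{C\omega},\qquad e^{f(Y)}=T^4.$$
Then $Y\asymp u^{1/(1+\beta)}$ and $u/Y\asymp\omega$.

### 4.1. The conjecture

For $\Re z\ge1/u$ and $|z|\ll T$, both $Z-Z_Y$ and its derivative are $O(u^2T^{-3})$. By (5), $Z_Y/Z-1$ and $H-H_Y$ are $O(T^{-2})$ there. So Lemma 3 applies, and
$$I(H)=I(H_Y)+O(1/T).\tag{8}$$
Move the contour of $I(H_Y)$ to $\Re z=-c_1/(2Y)$. On the new contour $H_Y\ll Y^2$, and the only pole crossed is $z=0$, with residue $\Phi(0)$. Lemma 2 gives
$$\psi(x)/x-1\ll u^3e^{-c_1u/(2Y)}+\ell/T\ll e^{-c_2\omega}$$
for some $c_2>0$. This already proves the Bateman–Diamond conjecture. The optimal constant needs two more lemmas.

### 4.2. A density estimate

**Lemma 4.** For fixed $A$, the function $Z_Y$ has $O(Y^9)$ zeros with $-A/Y\le\Re\rho\le0$, $|\Im\rho|\le2T$.

*Proof.* Let $|\Re z|\le2A/Y$, $1\le|z|\le5T$ and $Y\le Y'\le3Y$. Then $Z_{Y'}(z)-Z_Y(z)\ll YT^{-3}$, so (6) gives
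$$\int_{[0,Y']}e^{-zv}d\mu(v)=Z_Y(z)+O(1/|z|).\tag{9}$$
In particular, the integral over any interval $(Y',Y'']\subset[Y,3Y]$ is $O(1/|z|)$.

Let $\nu$ be the restriction of $\mu*\mu$ to $(2Y,3Y]$. It has mass $O(Y^2)$. Write $\hat\nu(z)$ as a double integral in $v,w$. Where $v>Y$, integrate first in $v$. Where $v\le Y$, we have $w>Y$, and we integrate first in $w$. This gives $\hat\nu(z)\ll Y/|z|$.

The measure $\mu*(\mathfrak m|_{[0,2Y]})$ equals $\delta_0$ on $[0,2Y]$. Its restriction $\kappa$ to $(2Y,3Y]$ satisfies $|\kappa|\le\nu$. If $\rho$ is one of our zeros and $|\Im\rho|\ge Y^2$, then by (9)
$$1+\hat\kappa(\rho)=\int_{[0,2Y]}e^{-\rho w}\int_{[0,3Y-w]}e^{-\rho v}d\mu(v)\,d\mathfrak m(w)\ll\frac Y{|\rho|}.$$
Hence $|\hat\kappa(\rho)|\ge1/2$.

Take $R$ such zeros with ordinates at least $Y^4$ apart. With suitable $|\epsilon_i|=1$, Cauchy–Schwarz gives
$$\frac{R^2}4\le\Big(\int\Big|\sum_i\epsilon_ie^{-\rho_iv}\Big|\,d\nu\Big)^2\ll Y^2\sum_{i,j}|\hat\nu(\rho_i+\bar\rho_j)|\ll RY^4+\frac{R^2}Y.$$
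So $R\ll Y^4$. By Lemma 3(a), each unit interval contains $O(Y)$ of the ordinates, and the result follows. ∎

### 4.3. The sharp zero-free region

**Lemma 5.** Fix $0<\lambda<\Lambda$ and $B\ge2$. If $L$ is large and $2L\le Y\le BL$, then $Z_Y$ has no zero with $-\lambda/L\le\Re z\le0$, $|\Im z|\le e^{f(L)}$.

*Proof.* Suppose $-b/L+it$ is such a zero. By (7), $|t|\ge t_0$. We construct an array from it. Fix a small $\varepsilon\in(0,1/3)$, and put
$$n=\lfloor\log^2L\rfloor,\quad d=\lceil(1+3\varepsilon)n\rceil,\quad r=e^{-\varepsilon/n},\quad z_k(w)=ikt+\frac{n(1-w)}L.$$
Call a quantity *negligible* if it is $O(L^{-A})$ for every $A$, uniformly for $1\le k\le d^2$.

*Step 1: polynomial approximation.* Let $L'=(1+\varepsilon)L$. For $|w|\le1+\varepsilon$ we have $|z_k|\gg1$ and $\Re z_k\ge-\varepsilon n/L$. Moreover
$$Z_Y(z_k)-Z_{L'}(z_k)\ll n^2Ye^{f(L)-f(L')+\varepsilon Bn},$$
which is negligible because $f(L')-f(L)\gg L^\beta$. Applying (6) at $L'$, we get
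$$Z_Y(z_k(w))\ll Le^{\varepsilon(1+\varepsilon)n}\qquad(|w|\le1+\varepsilon).$$

Let $P_k$ be the Taylor polynomial of degree $d$ of $Z_Y(z_k(w))$ at $w=0$. Since $(1+3\varepsilon)\log(1+\varepsilon)\ge\varepsilon(1+2\varepsilon)$, Cauchy's estimates give
$$P_k(w)-Z_Y(z_k(w))\ll Le^{-\varepsilon^2n}\qquad(|w|\le1+\lambda/n).$$
This is negligible. After subtracting a negligible constant from $P_1$, we may assume that $P_1(1+b/n)=0$.

For $|w|\le r$ we have $\Re z_k\gg1/L$, so $|Z(z_k)|\gg1/L$ by (5). Also $Z(z_k)-Z_Y(z_k)\ll n^2Ye^{f(L)-f(Y)}$. Therefore, with $\eta$ negligible,
$$P_k(w)=Z(z_k(w))\,(1+O(\eta))\qquad(|w|\le r).\tag{10}$$

*Step 2: power sums.* For $k\ge0$ and $|w|<1$,
$$\log Z(z_k(w))=\text{const}+\sum_{m\ge1}\frac{c_k(m)}mw^m,$$
where
$$c_k(m)=\int e^{-iktv}\,e^{-nv/L}\frac{(nv/L)^m}{(m-1)!}\,d\mathfrak p(v).$$
By (4), $\sum_mc_0(m)w^{m-1}=(1-w)^{-1}+O(n/L)$ for $|w|<1$. So, uniformly in $m$,
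$$|c_k(m)|\le c_0(m)=1+O(n/L).$$
Positivity of $\mathfrak p$ and of the Poisson kernel gives
$$c_0(m)+2\Re\sum_{k\ge1}r^{km}c_k(m)e^{ik\theta}\ge0.\tag{11}$$

Write $P_k(w)=P_k(0)\prod_{j=1}^d(1-a_{kj}w)$, allowing $a_{kj}=0$. Taking logarithms in (10) and using Cauchy's estimate,
$$\sum_ja_{kj}^m=-c_k(m)+O(\eta mr^{-m}).$$
Put $\alpha_{kj}=r^{k+1}a_{kj}$. By (11), their power sums satisfy
$$2\Re\sum_{k\le d^2}s_k(m)e^{ik\theta}\le r^mc_0(m)+O\Big(\sum_{k>d^2}r^k\Big)+O(\eta d^2mr^m).$$
The first error is $O(ne^{-\varepsilon n})$ and the second is $O(\eta n^3)$. So the right side is at most $r+O(n/L)<1$, for every $m\ge1$.

Thus $(\alpha_{kj})$ is a $d$-array. It has the entry $r^2/(1+b/n)$, so
$$d(1-r_d)\le(1+3\varepsilon)(\lambda+2\varepsilon)+o(1).$$
For small $\varepsilon$ and large $L$, this contradicts the definition of $\Lambda$. ∎

### 4.4. Conclusion

Fix $0<\lambda<\Lambda$ such that $C_\lambda:=\min_L(cL^\beta+\lambda/L)>C'$. Fix $B\ge2$ with $\lambda Bu/Y\ge C\omega$.

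Let $-b+it$ be a zero of $Z_Y$ with $b\ge0$ and $|t|\le2T$. Put
$$L=\max\big(Y/B,\ f^{-1}(\log(1+|t|))\big).$$
Then $2L\le Y\le BL$, so $b>\lambda/L$ by Lemma 5. For either value of the maximum,
$$bu+\log(1+|t|)\ge C_\lambda\omega.\tag{12}$$

Fix $A$ with $Au/(3Y)\ge\log T$. By Lemmas 3(b) and 4, we can choose $b_0\in[A/(3Y),A/(2Y)]$ and $T'\in[T,T+1]$ so that the left, top and bottom sides of the rectangle $[-b_0,1/u]\times[-T',T']$ stay at distance $\gg Y^{-10}$ from all zeros. On these sides $H_Y\ll Y^{11}$ by Lemma 3(a), so they contribute $O(u^{12}/T)$ to $I(H_Y)$.

The rectangle contains $O(Y^9)$ zeros. By (12), each contributes $O(e^{-C_\lambda\omega})$. Now (8) and Lemma 2 give $\psi(x)/x-1\ll u^{12}e^{-C_\lambda\omega}$. ∎

## 5. Proof of Theorem 2(a)

Take
$$Y=\frac u{\log^2u},\qquad T=\frac{Y^{\gamma-1}}{u\log u},\qquad\eta=u^2Y^{-\gamma}=\frac{(\log u)^{2\gamma}}{u^{\gamma-2}}.$$
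Then $\ell/T\ll\eta$. Put $Q=1-Z_Y/Z$, and define
$$q=(E\mathbf 1_{(Y,\infty)})*\mathfrak m,\qquad q_1(v)=vq(v)-\int_0^vq(w)e^{w-v}dw.$$
Then $Q=(1+z)\hat q$ and $-Q'=(1+z)\hat q_1$. Since $\int e^{-v/(2u)}d|\mathfrak m|\ll u$, Young's inequality gives, for $r=1,2,\infty$,
$$\|e^{-v/(2u)}q\|_r\ll uY^{1/r-\gamma},\qquad\|e^{-v/u}q_1\|_r\ll u^2Y^{1/r-\gamma}.\tag{13}$$
In particular, $Q\ll1/\log u$ for $\Re z\ge1/u$, $|z|\ll T$, so Lemma 3 applies. We estimate the three terms of
$$H=H_Y-Q'-\frac{QQ'}{1-Q}.$$

For the first, the contour shift of Section 4.1 gives $I(H_Y)=1+O(\eta)$, because $u/Y=\log^2u$.

For the second, extend $I(-Q')$ to the whole line. By (3) and (13), this costs $O(1/T)$. The full integral is $\int\varphi(w)e^wq_1(y+w)\,dw$, which is $O(\eta)$ by (13) with $r=\infty$.

For the third, Cauchy–Schwarz and Plancherel give
$$I\Big(\frac{QQ'}{1-Q}\Big)\ll T\,\|e^{-v/u}q\|_2\|e^{-v/u}q_1\|_2\ll Tu^3Y^{1-2\gamma}\ll\eta.$$
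Lemma 2 completes the proof. ∎

## 6. Constructing systems

Let $8\le V<U$, let $\tau$ be large, and let $M\le\tau^{1/2}$. A *block* is a real-valued function
$$g(v)=\sum_{l=1}^Ma_l\big(e^{\xi_lv}-e^{\xi_l'v}\big),\qquad a_l\in[-1,1],$$
with two properties:

- For each $l$, both $\xi_l$ and $\xi_l'$ have real part at most $-1/U$ and lie within $1/4$ of a common point $ik\tau$, where $k$ is an integer with $1\le|k|\le M$.
- We have $g(v)\ge e^{-v/V}-e^{-v/U}$ for $v\ge0$.

Associate with it the functions
$$B(z)=\prod_l\Big(\frac{z-\xi_l'}{z-\xi_l}\Big)^{a_l},\qquad\Delta(u)=\int_0^ue^{v-u}g(v)\,dv\ll\frac M\tau e^{-u/U}.$$
With principal powers, $B$ is analytic off the segments $[\xi_l,\xi_l']$. For $\Re z>0$ it equals $\exp\int_0^\infty g(v)e^{-zv}\,dv/v$.

Take blocks $g_j$ with $U_j\le V_{j+1}\to\infty$ and $\tau_{j+1}\ge\tau_j^4$. Define $F(1)=0$ and
$$dF(e^v)=\Big(1-e^{-v}+\sum_jg_j(v)\Big)\frac{e^v\,dv}v.$$
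The bracket equals
$$(e^{-v/V_1}-e^{-v})+\sum_j\big(g_j(v)+e^{-v/V_{j+1}}-e^{-v/V_j}\big).$$
All these terms are nonnegative, so we may integrate termwise. This gives
$$\exp\int_1^\infty y^{-1-z}dF(y)=\frac{1+z}z\prod_jB_j(z)\qquad(\Re z>0),$$
$$\int_1^x\log y\,dF(y)=x-1-u+x\sum_j\Delta_j(u).$$
The product and the sum converge because $\sum_jM_j/\tau_j<\infty$. These formulas show that $F$ satisfies the hypotheses of (D).

Take the system supplied by (D). By partial summation,
$$Z(z)=\frac{1+z}z\,e^{G(z)}\prod_jB_j(z),\tag{14}$$
where $G$ is analytic for $\Re z>-1/2$, and $G\ll\sqrt{\log(2+|\Im z|)}$ for $-1/3\le\Re z\le1$. So $Z$ has a simple pole at 0 with some residue $a>0$, and $Z(1/u)\ll u$.

Partial summation also gives, uniformly in $j$,
$$\psi(x)/x-1=\Delta_j(u)+O\big(e^{-u/V_j}+\tau_j^{-2}\big).\tag{15}$$
The first error term covers the earlier blocks, the discretization and the prime powers. The second covers the later blocks.

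Any $z$ is within $\tau_j/4$ of $ik\tau_j$ for at most one pair $(j,k)$ with $1\le|k|\le M_j$. The factors in (14) attached to all other pairs have product $\exp O(\sum_jM_j/\tau_j)=O(1)$. So only one pair $(j,k)$ needs to be considered at a time.

## 7. Proof of Theorem 1(b)

Put $c'=(1+\varepsilon)c$ and $\lambda=\Lambda+2\varepsilon$, with $\varepsilon>0$ so small that
$$C'':=\min_L(c'L^\beta+\lambda/L)<C'.$$
Fix $\vartheta$ with $\beta<\vartheta<\min(1,2\beta)$.

For arbitrarily large $n$, some $n$-array has a real entry at least $1-(\Lambda+\varepsilon)/n$. Multiply all its entries by $r=1-\varepsilon/n$. The new array satisfies (1) with $r^m$ on the right, has $|\alpha_{kl}|\le r$, and has a real entry at least $1-\lambda/n$. Put
$$L=n^{1/\vartheta},\quad V=L/n,\quad U=L/\varepsilon,\quad\tau=e^{c'L^\beta},$$
$$\chi_k(v)=\sum_{l=1}^n\big(e^{-v/V}-e^{-(1-\alpha_{kl})v/V}\big),\qquad g(v)=2\Re\sum_{k\le n^2}\chi_k(v)e^{ik\tau v}.$$
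Since $\chi_k(v)=-e^{-v/V}\sum_{m\ge1}s_k(m)(v/V)^m/m!$, we have
$$g(v)\ge-e^{-v/V}(e^{rv/V}-1)=e^{-v/V}-e^{-v/U}.$$
So $g$ is a block with $M=2n^3$. Apply Section 6 to a sufficiently sparse sequence of large such $n$.

**The integers.** Put $\alpha_{-k,l}=\overline{\alpha_{kl}}$. The factor of $B$ attached to $ik\tau$ is $P_k(w)$, where
$$P_k(w)=\prod_l(1-\alpha_{kl}w),\qquad w=\frac1{1+V(z-ik\tau)}.$$
As a power series, $P_k(w)=\exp(-\sum_m s_k(m)w^m/m)$. Since $|s_k(m)|\le1$, its coefficients have modulus at most 1. In particular, $|P_k(w)|\le2$ when $|\Im z-k\tau|\ge1$.

Take $T=\frac12e^{c'u^\beta}$ and $b=c'u^{\beta-1}$, and consider the rectangle $-b\le\Re z\le1/u$, $|\Im z|\le T$.

Blocks with $L>u$ have $\tau>2T$, so their product is analytic and bounded there. For a block with $L\le u$, we have $bL\le\log\tau$ and $bV\le c'L^{\beta-\vartheta}\le1/2$. Its factors are therefore analytic on the rectangle, and
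$$|P_k(w)|\le(n+1)(1-bV)^{-n}\le(n+1)e^{bL+(bL)^2/n}\le\tau T^{o(1)}.$$
The last step uses $(bL)^2/n\ll u^{2\beta-\vartheta}=o(u^\beta)$.

Hence $\prod_jB_j\ll1$ on the rectangle, except when $\Im z$ lies in one of $u^{O(1)}$ intervals of length 2. On those intervals it is at most $|\Im z|\,T^{o(1)}$. Moving the contour to $\Re z=-b$ and using (14) and (3) gives $I(Z)=a+O(T^{-1+o(1)})$. Since $c'>c$, Lemma 2 proves (N).

**The primes.** Fix a block and put $u_0=(c'\beta/\lambda)L^{1+\beta}$. Then
$$\log\tau+\lambda u_0/L=(1+\beta)\log\tau=C''u_0^{\beta/(1+\beta)}.\tag{16}$$
Let $b_1=\min_{k,l}(1-\Re\alpha_{kl})/V$, attained in row $k_0\ge1$. Then $0<b_1\le\lambda/L$.

By Lemma 1, only $O(\sqrt n)$ entries $\alpha$ of row $k_0$ have $\Re\alpha\ge1-2\lambda/n$. Apply (T), with $m=\lfloor u_0\rfloor$, to the corresponding numbers $\exp(b_1-(1-\alpha)/V)$. Since $\sqrt n\log L=o(L^\beta)$, there is $y=u_0+O(\sqrt n)$ with
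$$\Big|\sum_\alpha e^{-(1-\alpha)y/V}\Big|\ge e^{-b_1y-o(L^\beta)}.$$
The other terms of $\chi_{k_0}(y)$ total $O(ne^{-2\lambda y/L})$, and $y/L\asymp L^\beta$. Therefore
$$|\chi_{k_0}(y)|\ge e^{-b_1y-o(L^\beta)}.$$

On $J=[y,y+2\pi/\tau]$ we have $\chi_k'\ll ne^{-b_1y}$ for every $k$. Hence
$$\frac\tau{2\pi}\int_Jg(v)e^{-ik_0\tau v}dv=\chi_{k_0}(y)+O(n^3e^{-b_1y}/\tau).$$
Since $g=\Delta'+\Delta$, partial integration bounds the left side by $O(n^2\tau\max_J|\Delta|)$. By (16),
$$\max_J|\Delta|\ge\tau^{-1-\beta-o(1)}=\exp\big(-(C''+o(1))u_0^{\beta/(1+\beta)}\big).$$
The errors in (15) are $O(\tau^{-2})$ on $J$, which is smaller because $\beta<1$. This holds for every block of the sequence, and $C''<C'$. ∎

## 8. Proof of Theorem 2(b)

Fix a large integer $K$. Put
$$U=L^{(2\gamma+1)/(2\gamma-3)},\qquad\tau=L^{\gamma+3/K},\qquad a_k=(-1)^k(1-|k|/K),$$
$$g(v)=(e^{-v/L}-e^{-v/V})\sum_{0<|k|<K}a_ke^{ik\tau v}-(e^{-v/U}-e^{-v/L})\cos\tau v.$$
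The sum over $k$ is at least $-1$, by positivity of the Fejér kernel. So $g$ is a block with $M=2K$ when $8\le V<L$ and $L$ is large. Apply Section 6 with $V_1=8$ and $V_{j+1}=U_j$, letting $L_j$ grow so fast that also $V_j\le2^{-j}L_j^{1/K}$.

**The integers.** Take $T=e^{\sqrt u}$, and choose $T'\in[T,T+2]$ at distance at least 1 from all $k\tau_j$ with $0<k<K$. Move the contour of $I(Z)$ to $\Re z=-1/3$. The pole at 0 contributes $a\Phi(0)$, and the three new sides contribute $O(1/T)$.

There remain the integrals along both sides of the cuts $z=ik\tau-s$. All their singularities are integrable. On these cuts,
$$|e^{G(z)}/z|\ll\tau^{-1+o(1)}\ll L^{-\gamma-2/K}.$$

For $|k|\ge2$, the cut is $1/L\le s\le1/V$, and
$$|B|\ll\Big(\frac{1/V-s}{s-1/L}\Big)^{a_k}.$$
Since $|a_k|\le1-1/K$, we get $\int|B|e^{-su}ds\ll e^{-u/L}\ll L^\gamma u^{-\gamma}$.

For $|k|=1$, the cut is $1/U\le s\le1/V$, and
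$$|B|\ll(1/V-s)^{-1+1/K}\,|s-1/L|^{1/2-1/K}\,(s-1/U)^{1/2}.$$
The part $s\ge1/L$ again contributes $O(L^\gamma u^{-\gamma})$. The part $s\le1/L$ contributes
$$\ll VL^{-1/2+1/K}u^{-3/2}e^{-u/U}\ll VL^{-1/2+1/K}U^{\gamma-3/2}u^{-\gamma}=VL^{\gamma+1/K}u^{-\gamma}.$$

So block $j$ contributes $O(V_jL_j^{-1/K}u^{-\gamma})=O(2^{-j}u^{-\gamma})$ to $I(Z)$. Summing over $j$ and applying Lemma 2 proves (N′).

**The primes.** For $u\in[U,U+1]$, direct integration gives
$$\Delta(u)=-\frac{e^{-u/U}\sin\tau u}\tau+O\big(\tau^{-2}+e^{-U/L}\big).$$
Since $U/L$ is a positive power of $L$, this error and the errors in (15) are $o(1/\tau)$. So there are arbitrarily large $x$ with
$$|\psi(x)-x|\gg\frac x\tau\asymp\frac x{(\log x)^{\delta_K}},\qquad\delta_K=\Big(\gamma+\frac3K\Big)\frac{2\gamma-3}{2\gamma+1}.$$
As $K\to\infty$, $\delta_K\to\gamma-2+\frac2{2\gamma+1}$. Choosing $K$ with $\delta_K<\delta$ completes the proof. ∎
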